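# Positive definite spherical functions on the groups O(p,q)

Claude

*Autonomous unpublished manuscript*

## 0. Introduction

**0.1. The problem.** Let $G=\mathrm O(p,q)$, $K=\mathrm O(p)\times \mathrm O(q)$, $p\le q$. The spherical functions $\Phi_\nu$ on $G/K$ are indexed by $\nu\in\mathbb C^p$, modulo permutations and changes of signs. The positive definite ones correspond to the irreducible unitary representations of $G$ having a $K$-fixed vector. Every invariant positive definite kernel on $G/K$ is an integral of them.

Neretin [Ne] computed this integral for the Berezin kernels. For small values of the parameter he met many singular unitary representations, and he remarked that no explicit description of the spherical unitary dual of $\mathrm O(p,q)$ was available. The split cases $q-p\le 1$ were later settled by Barbasch [Ba].

In this paper we determine the spherical unitary dual for **all** $p<q$ (Theorem 2.1). The parameter is encoded by a system of segments on the real line. Unitarity is equivalent to a list of containment and parity rules for these segments.

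**0.2. Bibliographical comments.** Rank one is due to Kostant [Ko]. For rank two see Knapp–Speh [KS] and Baldoni-Silva–Knapp [BK], and for $\mathrm{GL}(n)$ see Vogan [Vo]. For split groups see [Ba], [MT] and the recent paper [Ci]. For nonsplit groups, necessary conditions come from Hecke algebras [CT] and from Shimura operators [SZ], and sufficient conditions come from Arthur packets [AIMV]. The algorithm of [ALTV] decides the unitarity of any given representation. I know of no earlier description for arbitrary rank and signature.

Several ideas below are borrowed. Strings, parity rules and deformation to the Stein series come from [Ba], and we use the theorem of [Ba] for $\mathrm{SO}(p,p+1)$. The passage to smaller groups is modelled on Bernstein's use of derivatives [Be]. The weight in Section 3 is Gustafson's [Gu], and its relation to interpolation polynomials goes back to Okounkov [Ok] and Rains [Ra]. Comparing an analytically continued expansion with the true spectral measure is the method of [Ne, Sections 4–5].

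**0.3. Contents.** Section 1 contains preliminaries, and Section 2 states the result. In Section 3 we expand the restriction of $\Phi_\nu$ to $\mathrm O(p-1,q)$. In Section 4 the positivity of this expansion gives the necessity of our conditions. Section 5 proves their sufficiency.

## 1. Preliminaries

We write $\mathbb N=\{0,1,2,\dots\}$ and
$$d=(q-p-1)/2 .$$

### A. Parameters

**1.1. Reduction to real parameters.** We normalize $\nu$ so that $\Phi_\rho=1$, where $\rho_i=(p+q)/2-i$. We call $\nu$ *unitary* if $\Phi_\nu$ is positive definite. The unitary parameters form a closed set.

Change signs so that $\operatorname{Im}\nu_i\ge0$, and group the coordinates by their imaginary parts. By [Kn, Theorem 16.10], $\nu$ is unitary if and only if two conditions hold. The real coordinates must form a unitary parameter, with the same $d$. The real parts in each other group must form a spherical unitary parameter of some $\mathrm{GL}(n,\mathbb R)$. The latter parameters are those induced from trivial characters and Stein complementary series [Vo]. So we only have to treat real $\nu$.

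**1.2. The multiset $E$.** Take the $2p$ numbers $\frac12\pm\nu_i$ and delete pairs $\{e,-e\}$ as long as possible. Denote the result by $E$. Its sum is $p$, and its odd power sums determine $\nu$. Keeping $d$ fixed, we speak of unitary multisets, and write $\pi(E)$ for the irreducible spherical representation. In unions of multisets, opposite pairs are deleted.

A pair $\{a,b\}$ with $a+b=k\in1+\mathbb N$ corresponds to the *string*
$$a-\tfrac12,\ a-\tfrac32,\ \dots,\ \tfrac12-b .$$
This is the parameter of the character $\chi(a,b)=|\det|^{(a-b)/2}$ of $\mathrm{GL}(k,\mathbb R)$. Induction from trivial characters and from the Stein series shows that unitarity is preserved by adjoining
$$\{a,a\}\quad(2a\in1+\mathbb N)\qquad\text{or}\qquad\{a,a,b,b\}\quad(a+b\in1+\mathbb N,\ |a-b|\le1).\tag{1.1}$$

**1.3. Segments.** There is a unique partition of $E$ into pairs with positive integer sums such that
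$$a+b\notin\{0,1,\dots,\min(k,k')-1\}\tag{1.2}$$
whenever $a,b$ lie in different pairs, with sums $k,k'$.

For existence, start from the pairs $\{\frac12\pm\nu_i\}$. If (1.2) fails, pair $a$ with $b$ and pair their partners together. This increases $\sum k^2$, so the process stops. For uniqueness, two elements with the least positive integer sum must form a pair, and we proceed by induction.

We regard a pair $a\le a'$ as a *segment* $[a,a']$. Its *length* is $a+a'$, its *width* is $a'-a$, and its *center* is $(a+a')/2$. It *contains* $w$ if $a<w<a'$. It is *integral* if its ends lie in $d+\mathbb Z$. The *class* of a number $w$ is the set $\pm w+\mathbb Z$.

### B. Intertwining operators

**1.4. Two formulas.** We write $\sigma\times\tau$ and $\sigma\rtimes\pi$ for normalized induction to a general linear group and to an orthogonal group. Let
$$R(\sigma,\tau):\sigma\times\tau\to\tau\times\sigma,\qquad A_\pi(\chi):\chi\rtimes\pi\to\chi^{-1}\rtimes\pi$$
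be the standard operators in the compact picture, normalized to fix the spherical vector. We have $R(\tau,\sigma)R(\sigma,\tau)=1$ and $A_\pi(\chi^{-1})A_\pi(\chi)=1$. *Regular* means holomorphic in the exponent of $\chi$.

If $\pi$ is the spherical subquotient of $\sigma\rtimes\pi_0$, then $A_\pi(\chi)$ is induced on a subquotient by
$$R(\sigma,\chi^{-1})\,A_{\pi_0}(\chi)\,R(\chi,\sigma).\tag{1.3}$$
The operator $R(\sigma,\chi^{-1})$ is regular if $R(\chi,\sigma^\vee)$ is. If $\pi$ is unitary, then $A_\pi(\chi)$ is self-adjoint. If moreover $A_\pi(\chi)\ge0$, the parameter of $\chi\rtimes\pi$ is unitary.

Let $\chi=\chi(w,\bar w)$ and $k=w+\bar w$. Here $w,\bar w$ are real, and the bar only denotes the other end. Number the boxes of a Young diagram by column $i\ge0$ and row $j\ge0$. The operator $R(\chi,\chi(e',e))$ is the cosine transform on a Grassmannian. After a fixed unitary identification of its two spaces, its eigenvalues are [OP]
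$$\prod_{(i,j)\in\lambda}\frac{e'+\bar w+2i-j}{e+w+2i-j},\tag{1.4}$$
where $\lambda$ has at most $\min(k,e+e')$ rows. So it is regular unless $e'\in w+1+\mathbb N$ and $e<\bar w$.

For the trivial representation $\pi_0$ of $\mathrm O(q-p)$, the eigenvalues of $A_{\pi_0}(\chi)$ have the form
$$\prod_{(i,j)\in\lambda}\frac{d+\bar w+i-j}{d+w+i-j},\tag{1.5}$$
where $\lambda$ has at most $k$ rows. Indeed, $\chi\rtimes\pi_0$ is the space of $\mathrm O(q-p)$-invariants in the degenerate series of $\mathrm O(N,N)$ on $C^\infty(\mathrm O(N))$, $N=k+q-p$. For that series (1.5) is classical [Jo], [Sa]. So $A_{\pi_0}(\chi)$ is regular unless $\bar w\in d+1+\mathbb N$.

**1.5. Chains.** A *chain* is a finite subset $C\subset\mathbb R$ in which neighbours differ by odd integers. Let $\sigma_C$ be the irreducible spherical representation of $\mathrm{GL}(|C|,\mathbb R)$ with parameter $C$.

**Lemma 1.1.** *Suppose that, for each $t$ in the string of $\chi$, the least element of $C\cap[t,\infty)$ lies in $t+2\mathbb N$. Then $R(\chi,\sigma_C)$ is regular. In particular this holds if $C$ contains the string.*

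*Proof.* By factorization we may assume $\chi=|\cdot|^t$. Group the elements of $C\cap[t,\infty)$ into consecutive pairs, starting from the least. The remaining elements of $C$ give regular operators by (1.4). So let $C=\{z',z\}$, where $z'=t+2h$ and $z=z'+2g+1$.

Then $\sigma_C$ is the subspace of $|\cdot|^{z'}\times|\cdot|^z$ with $\mathrm{SO}(2)$-weights of absolute value $\le2g$. The operator exchanging $t$ and $z'$ acts on the weight $2j$ of $\mathrm{SO}(2)_{12}$ by
$$\mathrm{const}\cdot\prod_{0\le u<h}\bigl(j^2-(u+\tfrac12)^2\bigr).$$
It is thus a polynomial of degree $2h$ in the generator, and changes the weights of $\mathrm{SO}(2)_{23}$ by at most $2h$. The operator exchanging $t$ and $z$ has simple poles, and only on weights of absolute value $>2g+2h$. Hence the product is regular. ⊠

### C. The split case

**1.6.** We need the following part of [Ba, Theorem 3.1].

**Theorem 1.2.** *Let $d=0$.*

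a) *If $E$ is unitary, each segment either has both ends in $\mathbb N$, or is $[\tau-x,\tau+x]$ with $\tau\in\frac12+\mathbb N$, $x<\frac12$, or is $[\tau-x,\tau+x]$ with $\tau\in1+\mathbb N$, $0<x<1$. If $\tau\notin E$, the number of segments of the last kind with center $\tau$ is even.*

b) *Every $E\subset\mathbb N$ is unitary. So is $E\cup\{\tau\pm x\}$ if $0<\tau\in E$ and $x$ is small.*

In the language of [Ba], the nilpotent orbit in $\mathfrak{sp}(2p)$ has a Jordan block $2e$ for each $e\in E\cap\mathbb N$, and two blocks $2\tau$ for each remaining segment.

## 2. Formulation of results

**2.1. Floors and supports.** Let $-n<0$ be the left end of a segment $I$.

Its *floor* is the largest $m\in E$ with $m\in n-2\mathbb N$ and $m>-n$. If the floor exists, then $n>1$, and we call $\{-n,m\}$ a *gap*. A longest segment having $m$ as an end is called a *support*. We denote its other end by $f$; both $f\le m$ and $f>m$ may occur. The *ladder* of $-n$ consists of the points of $n-2\mathbb N$ above the floor, or above $-n$ if there is no floor.

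We call $I$ *thick* if $n>1$ and $I$ either has length $\ge2$ or is a support. In that case consider all segments of length $\ge2$, together with the pair $\{f,m+1\}$ if the floor exists. Among their presentations $\{f',m'\}$ with $m'\in n-1-2\mathbb N$ and $m'>\frac12$, take the one with the largest $m'$, and then with the largest $f'$. If it exists, $m'$ is the *second floor* and $\{f',m'\}$ is the *second support*.

**2.2. Barriers.** The *barriers* of a segment $I=[e,e']$ are the following pairs of numbers. Types (b)–(e) occur only if $e=-n<0$, and types (d), (e) only if $I$ is thick.

- (a) $(e,w)$, where $w\in e'-1-\mathbb N$, $w>e$ and $w\ge -e$.
- (b) $(-n,w)$, where $w$ is on the ladder of $-n$.
- (c) $(f,m)$, if the floor exists and $f<m$.
- (d) $(1-w,w)$, where $w\in n-1-2\mathbb N$ exceeds $\frac12$ and the second floor, if there is one.
- (e) $(f',m')$, if the second floor exists and $f'<m'$.

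A segment $[a,a']$ other than $I$ *crosses* a barrier $(u,w)$ of $I$ if $u\le a<w<a'$. A second copy of $I$ counts as another segment.

**2.3. The classification.**

**Theorem 2.1.** *Let $p<q$ and $\nu\in\mathbb R^p$. The function $\Phi_\nu$ is positive definite if and only if the following conditions hold.*

**(A)** *A segment crossing a barrier $(u,w)$ lies in the open interval $(w-1,w+1)$, and is neither a support nor a second support. For each barrier, the number of crossing segments of each length is even.*

**(B)** *If $m$ is the floor of $-n$, no segment with left end $>-n$ contains both $m$ and $m+1$.*

**(C)** *All elements of $E$ are $\ge-d$. A nonintegral segment with right end $>d+1$ contains at most one point of $d+\mathbb Z$. If $\tau\in d+1+\mathbb N$ and $\tau\notin E$, the number of nonintegral segments with center $\tau$ is even.*

Together with 1.1, this describes the whole spherical unitary dual.

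**2.4. Examples.** For $p=1$ we obtain $|\nu|\le(q-p)/2$.

Let $p=2$, $\nu=(x,y)\ne\rho$ and $x\ge y\ge0$. Then $\nu$ is unitary exactly when $x\le(q-p)/2$ and either $x-y$ is an odd integer or the interval $(x-y,x+y)$ contains no odd integer.

For any $p$, every chain in $(0,(q-p)/2]$ is unitary. The discrete components found in [Ne] for $\alpha>p-1$ have this form.

## 3. Restriction to O(p−1,q)

In this section we also allow $p>q$. In that case we append $\rho_{q+1},\dots,\rho_p$ to $\nu\in\mathbb C^q$ before forming $E$. Thus, for $p<q$, exchanging the roles of $p$ and $q$ replaces $E$ by
$$E^*=E\cup\{d,d+1\}.$$

**3.1. A functional.** Let $E$ consist of $2r$ numbers with sum $p>0$. Opposite pairs are allowed here. Put $N(s)=\prod_{e\in E}(s+e)$, and for an even polynomial $h$ put
$$Th(s)=\frac{N(s)h(s+1)-N(-s)h(s-1)}{s}.$$
The leading term of $T(s^{2j})$ is $2(p+2j)s^{2j+2r-2}$. Hence the space $\mathcal L_E$ of functionals on even polynomials that annihilate the image of $T$ has dimension $r-1$.

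Take a basis $\ell_1,\dots,\ell_{r-1}$ of $\mathcal L_E$. For a symmetric polynomial $P$ in $s_1^2,\dots,s_{r-1}^2$ put
$$\langle P\rangle_E=\frac{(\ell_1\otimes\dots\otimes\ell_{r-1})(\Delta P)}{(\ell_1\otimes\dots\otimes\ell_{r-1})(\Delta)},\qquad \Delta=\prod_{i<j}(s_i^2-s_j^2).$$
We write $Q(z)=\prod_j(z^2-s_j^2)$.

**Lemma 3.1.** a) *If $\tilde E$ is obtained by replacing an element $e$ by $e+2$, then*
$$\langle P\,Q(e)\rangle_E=\frac1p\prod_{b\in E\setminus\{e\}}(e+b)\cdot\langle P\rangle_{\tilde E}.$$
b) *If $E$ consists of $E_1$ and a pair $\pm m$, then $\langle P\rangle_E=\langle P(m,\cdot)\rangle_{E_1}$.*

*Proof.* a) We have $T\bigl(((e+1)^2-s^2)h\bigr)=(e^2-s^2)\tilde Th$. So multiplication by $e^2-s^2$ maps $\mathcal L_E$ to $\mathcal L_{\tilde E}$, and it remains to compute $\langle Q(e)\rangle_E$. The monic polynomial $\langle Q(z)\rangle_E$ is annihilated by $\mathcal L_E$, because $\Delta Q(z)$ is a Vandermonde determinant. So it equals $(T1)(z)/2p$. Put $z=e$.

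b) Here $\mathcal L_E$ is the preimage of $\mathcal L_{E_1}$ under multiplication by $m^2-s^2$, and it contains $\delta_m$. ⊠

**3.2. Integral representation.** Now let $E$ be real and without opposite pairs. A *step* replaces the least element $-w<0$ by $2-w$, and then deletes an opposite pair if one appears.

We call $E$ *separated* if its negative elements have multiplicity one and, for any two of them $-n<-v$, neither the ladder nor the floor of $-n$ meets $(-v,v]$. In a separated multiset all floors exceed $-1$, and different gaps are disjoint.

**Lemma 3.2.** *The functional $\langle\cdot\rangle_E$ is an exponentially decreasing distribution. On its support each $s_j^2$ is real and at most $n^2$, where $-n=\min(E\cup\{0\})$.*

*If $E$ is separated, this distribution is a measure. Choose a set $S$ of at most $r-1$ points as follows:*

- *for each gap, exactly one point, either on its ladder or equal to its floor;*
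- *for each negative element belonging to no gap, at most one positive point of its ladder.*

*Then the measure has a nonzero component on the configurations consisting of $S$ and of generic imaginary points.*

*Proof.* Consider
$$W(s)=\frac{\prod_{e\in E}\Gamma(\frac{e+s}2)\Gamma(\frac{e-s}2)}{\Gamma(s)\Gamma(-s)}.$$
It satisfies
$$W(s)N(s)/s=W(s+2)N(-s-2)/(s+2).\tag{3.1}$$
Let $\varphi$ be a polynomial of degree $\le r-2$. Then $W(s)\varphi(\cos\pi s)$ decreases exponentially on $i\mathbb R$. If $E$ has no negative elements, a shift of the contour shows that the measures $\ell_\varphi=W(s)\varphi(\cos\pi s)\,ds$ belong to $\mathcal L_E$. By dimension they exhaust it.

Any $E$ is brought to this case by finitely many steps. By the proof of Lemma 3.1, each element of $\mathcal L_E$ arises from some $\ell_\varphi$ by repeatedly dividing by $w^2-s^2$, $|w|\le n$, and adding a multiple of $\delta_w$. This proves the first assertion.

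Let $E$ be separated and have no gaps. Then no two elements have sum in $-2\mathbb N$, and no two negative elements are congruent modulo $2$. Continue $\ell_\varphi$ analytically in $E$. It acquires a point mass at each positive point $w=n-2i$ of each ladder, coming from a simple pole. Up to a nonzero constant, this mass is
$$\varphi(\cos\pi n)\,\frac{1}{i!\,(i-n)_i\,\Gamma(w)}\prod_{b\ne-n}\Gamma(\tfrac{b+w}2)\,\Gamma(\tfrac{b-w}2).$$
All factors after the first are finite and nonzero. The numbers $\cos\pi n$ are distinct for different ladders. So the determinant defining $\langle\cdot\rangle_E$ reduces to a nonzero Vandermonde determinant in the $\cos\pi s_j$.

Finally, a gap $\{-n,m\}$ gives an element of $\mathcal L_E$ supported on $m,m+2,\dots,n$. Its masses are determined by (3.1), a mass at $0$ being halved, and by separation they are nonzero. Let $E^\flat$ be $E$ with all gaps deleted. By Lemma 3.1, multiplication by $\prod(w^2-s^2)$, taken over all these points, identifies the quotient of $\mathcal L_E$ by these elements with $\mathcal L_{E^\flat}$. The determinant is therefore block triangular, and the claim follows. ⊠

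**3.3. The restriction formula.** Let $\nu$ be real and unitary. By the Bochner–Godement theorem,
$$\Phi_\nu|_{\mathrm O(p-1,q)}=\int\Phi_{\nu'}\,d\mu(\nu')$$
for a probability measure $\mu$ on unitary parameters.

**Theorem 3.3.** *The measure $\mu$ is the image of $\langle\cdot\rangle_E$ under the map sending $(s_j)$ to the parameter with multiset*
$$(E-\tfrac12)\cup\bigcup_j\{\tfrac12\pm s_j\}.$$

*Proof.* First we compare moments. By Lemma 3.1 b) we may keep all $2p$ numbers $\frac12\pm\nu_i$, and then $\nu'=s$.

Let $q>p$. Put $\mathcal GP(\nu)=\langle P\rangle_E$. Let $\mathcal RP(\nu)$ be the value at the origin of the invariant differential operator with eigenvalue $P$, applied to the restriction of $\Phi_\nu$. Both are symmetric polynomials in the $\nu_i^2$, of degree $\le\deg P$. For $\mathcal R$ this follows from the Harish-Chandra homomorphism. For $\mathcal G$ it holds because $T(s^{2j})$ has constant leading coefficient in $s$, and total degree $2j+2p-2$ in $(s,\nu)$.

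Let $\nu=\rho+2\lambda$, where $\lambda$ is a partition. Then both functionals are supported on the points $\rho'+2\lambda'$ with $\lambda_{i+1}\le\lambda_i'\le\lambda_i$, where $\rho'$ refers to the subgroup. For $\mathcal R$ this is the branching rule for finite-dimensional representations. For $\mathcal G$ it holds because $E$, after cancellation, has $r-1$ gaps. In particular $\mathcal RP=\mathcal GP$ at the rectangular partitions $\lambda=(m^p)$.

We now use interpolation polynomials [Ok], [Koo]. For each partition $\kappa$ there is, up to a factor, a unique nonzero symmetric polynomial $I_\kappa$ in the $\nu_i^2$ that has degree $\le2|\kappa|$ and vanishes at $\rho+2\lambda$ for all $\lambda\not\supset\kappa$. Its top part is the zonal polynomial in the $\nu_i^2$.

Let $I'_\kappa$ be the corresponding basis for the subgroup. By the above, $(\mathcal R-\mathcal G)I'_\kappa$ is a multiple of $I_\kappa$. It vanishes at $\lambda=(m^p)$, whereas $I_\kappa$ does not for large $m$. Hence $\mathcal R=\mathcal G$.

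For fixed $p$ this identity is polynomial in $q$, so it holds for all $q$. To see this, average a product of Casimir elements of $\mathfrak o(p-1,q)$ over $\mathrm O(p)$. Modulo $U(\mathfrak g)\mathfrak k$ we obtain complete contractions of words in the generators of $\mathfrak p$. Reordering turns these into polynomials in the Casimir elements of $\mathfrak g$, and $q$ enters only through closed sums over an index. The eigenvalues of Casimir elements are polynomial in $q$ and in the parameter $\nu\in\mathbb C^p$.

It remains to pass from moments to measures. Use the elementary symmetric functions of the $s_j^2$ as coordinates. On both supports these coordinates are real and $\operatorname{Re}s$ is bounded. So $C=-\sum s_j^2$ is proper and bounded below there. The moments of $C$ are $O(B^k(2k)!)$ for some $B$.

For each $P$, the image of $P\cdot(\mu-\langle\cdot\rangle_E)$ under $C$ is thus a distribution on a half-line, with zero moments and decay $e^{-\varepsilon\sqrt C}$. Its cosine transform in $\sqrt C$ vanishes, so it is zero. Hence, for $g\in C_c^\infty(\mathbb R)$, the compactly supported distribution $g(C)(\mu-\langle\cdot\rangle_E)$ annihilates all polynomials, and is zero. ⊠

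## 4. Necessity of the conditions

By (1.1) we may adjoin $\{L,L\}$ with $L$ very large. This does not affect (A)–(C). It also makes the bound $|S|\le r-1$ in Lemma 3.2 automatic, because $E^\flat$ then has a segment with no negative end. We assume throughout this section that it has been done.

**4.1. The sign rule.**

**Lemma 4.1.** *A unitary $E$ is separated. If $w>0$ is on the ladder of $-n$, the number of elements in $(-n,w)$ is even.*

*Proof.* Suppose that $\langle\cdot\rangle_E$ is a positive measure and that $-n<0$ is the least element. Then $Q(n)\ge0$ on the support. Lemma 3.1 gives:

(∗) the number of other elements less than $n$ is even, and the functional remains positive after a step.

We can *remove* a negative element $-v$, preserving unitarity, by adjoining $\{v,v,v',v'\}$ as in (1.1). We may choose $v'\ge v$. Alternatively we may choose $v'$ so that $v'\le v$ or $v'<1$.

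Suppose $-n$ is multiple, and remove all lower elements. If $n<1$, then (∗) before and after one step gives a contradiction. If $n\ge1$, remove the other negative elements as well. Make steps until the last time that the least element $-w<0$ is multiple. The next step multiplies the measure by $Q(w)$, so it leaves no mass on $\{Q(w)=0\}$. For $w=1$ this contradicts Lemma 3.1 b). For $w\ne1$ the new multiset has the single negative element $-w$, and we contradict Lemma 3.2.

It suffices to check separation for consecutive negative elements $-n<-v$. Remove the elements below $-n$. We can make $-v$ a least element either by removing $-n$ or by making steps. If the ladder or the floor of $-n$ meets $(-v,v]$, the two counts in (∗) differ by one. This is impossible.

For the last assertion, remove the elements below $-n$, move $-n$ to $-w$ by steps, and apply (∗). ⊠

**4.2. Descents.** Let $E$ be unitary, and choose $S$ as in Lemma 3.2. Form $E^+$ by adjoining $\{1\pm s\}$ for all $s\in S$ and deleting pairs with sum $1$. By Theorem 3.3 and 1.1, *the multiset $E^+-\frac12$ is unitary, with $d$ increased by $\frac12$*. We call it a *descent* of $E$.

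We describe a descent in the unshifted coordinates of $E^+$. There Lemma 4.1 says:

(∗∗) an element $e<\frac12$ of $E^+$ has multiplicity one, and $(e,1-e)$ contains an even number of elements of $E^+$.

Choosing $s=\pm a$ with $a\in E$ simply replaces $a$ by $a+1$. We say that $a$ is *raised*. Unless stated otherwise, we raise $-n$ in each gap $\{-n,m\}$ and choose nothing else. The segment of $-n$ then keeps width $>2$.

The segments of a descent are obtained as follows. Raise each chosen element in a longest segment having it as an end. Add $[1-s,1+s]$ for the other $s\in S$. Discard the pairs with sum $1$.

To check (1.2), note that $a+b<\min(k,k')$ means that each of $a,b$ is less than the partner of the other. Raising an end of a longest segment cannot create this situation. The only other way to violate (1.2) is to use two points $s,s'\in S$ with $\pm s\pm s'=1$ that create a new pair with sum $1$. This does not happen in the descents whose segments we use below.

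**4.3. Proof of (A).** We use induction on $\lceil2w\rceil$, for all unitary multisets at once. A descent lowers $w$ by $\frac12$. If $w\le0$, the barrier is of type (b), and by separation nothing crosses it.

Two remarks will be used in both remaining cases. Suppose $w$ is the right member of a barrier of a descent. By induction, its crossing segments have width $<2$ and lie outside the class of $w$. In the descents below, every modified segment has width $>2$ or lies in the class of $w$. So the crossing segments are unmodified segments of $E$.

Moreover, they are neither supports nor second supports in $E$. A support stays a support when $-n$ is raised. A second support becomes a support under the choices listed for type (e) below, and choices in another class do not affect the barrier.

*Case 1: the barrier $(u,w)$ has $u+w\ge1$.* We choose a descent according to the type.

- Type (a). Leave $u$ unraised; if it has a floor, raise the floor. The barrier persists.
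- Type (c). Raise $m$, and leave $f$ unraised in the same way. We get a barrier of type (a).
- Types (d), (e). Raise the floor of $-n$ if it exists. If $I$ has length $1$, raise its right end, which is a floor. Leave $f'$ unraised. The second floor becomes the floor of $-n$. We get the barrier $(-n,w)$ of type (b), or the barrier $(f',m')$ of type (c).

A segment crossing the original barrier has length $\ge2$. It is either unchanged, or has its left end raised from a position below $w-1$. So it crosses the new barrier. Conversely, a segment crossing the new barrier is unmodified and lies in $(w-1,w+1)$, so it crosses the original one. This proves (A) in Case 1.

*Case 2: $u=-n$, and $w>0$ is on its ladder.* By separation, a crossing segment $[a,a']$ has $a>-w$. By Lemma 4.1 the total number of crossing segments is even.

Choose the point $s=w$ on this ladder. If $w>\frac12$, then $(1-w,w)$ is a barrier of the descent. The end $a$ cannot have a floor, since its raised segment would cross this barrier with width $>2$. The crossing segments with $a\ge1-w$ satisfy (A) by induction.

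Call the others *exceptional*. Their number is even. We show that they have length $1$, are not supports, and lie in $(w-1,w+1)$.

Suppose that an exceptional segment has $a<w-1$, so that $a<0$. If $a$ is not a floor, raising it adds exactly one element to $(1-w,w)$. This contradicts (∗∗). So $a$ is the floor of some $-N$, and $N\le n$ by separation. If $N<n$, then $w-1<N<w$, so the segment of $-N$ crosses our barrier. We have excluded this. Hence $a$ is the floor of $-n$, and $w>1$. If $w\ge1$, this argument applies to every exceptional segment. Then there is at most one, and so there is none.

Thus we may assume $w<1$ and $a\ge w-1$. By separation, $-n$ has no floor and $a$ is not a floor.

Suppose the segment has length $\ge2$, or is a support. In the second case raise its right end. Then $a<\frac12$ survives in the descent, and $(a,1-a)$ contains $1-w$ but not $1+w$. Now omit the choice $s=w$; if $-n$ is the floor of some $-N$, replace this choice by $s=N$. The two descents cannot both satisfy (∗∗). So the segment has length $1$ and is not a support.

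Finally, suppose $a=w-1$. The elements of $(a,-a)$ are exactly the left ends of the other exceptional segments. Their number is even by Lemma 4.1, so the total is odd. This contradiction gives $a>w-1$. Also $a'=1-a<w+1$. ⊠

**4.4. Proof of (B).** Suppose a segment $[e,b]$ satisfies $-n<e<m<b-1$. Separation gives $e>-m$. So $m>0$, and the segment has length $\ge2$. It cannot cross the barrier (c), by (A). Hence $f>e$.

If the support has length $\ge2$, raise $-n$ and leave $e$ unraised. The configuration persists with smaller $m$. So we may assume $f=1-m$. Then $e<\frac12$. The choice $s=m$ adds one element to $(e,1-e)$, and the choice $s=n$ adds none. This contradicts (∗∗). ⊠

**4.5. Proof of (C).** Apply descents to $E^*$. Each lowers $d$ by $\frac12$, so the point $d$ stays fixed in unshifted coordinates. The effect on $E$ is as in 4.2, except that elements equal to $-d$ or $-d-1$ are raised automatically. After $2d$ descents we reach the case of Theorem 1.2. There, in unshifted coordinates, all surviving elements must be $\ge d$.

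An element less than $-d$ can be raised in every descent, and it still ends below $d$. So there is no such element.

Next let $[a,a']$ be nonintegral, with $a<d$ and $a'>d+1$. Raise its left end only when that end has a floor or the segment has length $1$. The segment survives, and its left end stays below $d$. So there is no such segment.

The remaining nonintegral segments mentioned in (C) have $a>d$, and they survive unchanged. No new elements greater than $d$ appear. Now (C) follows from Theorem 1.2 a). ⊠

## 5. Sufficiency of the conditions

Let $E$ satisfy (A)–(C). We remove segments from $E$, and show each time that unitarity of the smaller family implies unitarity of the larger one. Floors, supports and barriers always refer to the original $E$.

**5.1. Preparations.** Call a segment *rigid* if it is integral and its right end exceeds $d$. Call it *permanent* if it is rigid, or is a support, or its left end has a floor.

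Permanent segments cross no barriers. For the last two kinds this is immediate from (A). A rigid segment crossing a barrier of $I$ would have width $1$ and lie inside $I$, with $I$ nonintegral. This contradicts (C).

We record three consequences.

1. A support satisfies $f<m+2$, since $m+2$ is on the ladder.
2. At most one rigid segment has left end $<d$. Otherwise one would cross a barrier $(e,d)$ of another.
3. Let $-n''<-n<-\frac12$ be elements, and let $I=[-n,b]$. Then $-n''$ has a floor $\ge b-1\ge n$. Indeed, $I$ has width $>2$, so it contains no point of the ladder of $-n''$, and then (B) applies.

By 3, the support of $-n''$ is neither the support nor the second support of $-n$. Otherwise it would cross $(-n,n)$.

For each $\tau\in d+1+\mathbb N$ with $\tau\notin E$ we add an *extra barrier* $(\tau-1,\tau)$. By definition it is crossed by the nonintegral segments with center $\tau$. It satisfies (A), by (C). The barriers of a family of segments are the barriers of its members together with the extra ones.

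**Lemma 5.1.** *Let $E_0\subset d+\mathbb Z$ have all elements $\ge-d$ and at most one element $<d$. Then $E_0$ is unitary. If $d<\tau\in E_0$, then $A_{\pi(E_0)}(\chi(\tau,\tau))=1$.*

*Proof.* Apply Theorem 1.2 b) to $E_0+d$, and make $2d$ descents with $S=\varnothing$. No gaps occur. This shows that $E_0$ is unitary, and that so is $E_0\cup\{\tau\pm x\}$ for small $x$.

For generic $x$ the representation $\chi(\tau+x,\tau-x)\rtimes\pi(E_0)$ is irreducible, so its operator $A$ is positive. At $x=0$ the operator is a unitary involution. It must therefore be $1$. ⊠

**5.2. Regularity.**

**Lemma 5.2.** *Let $\mathcal F$ be a family of segments including all permanent ones. Let $J=[a,a']$ be a further segment, of width $\le2$, whose barriers are crossed by no member of $\mathcal F$. Let $a<w<a'$ and $\bar w=a+a'-w$. Assume that:*

- *$J$ crosses no barrier $(u,w)$ of $\mathcal F$;*
- *$\mathcal F$ includes every segment $\{f',m'\}$ that is a second support with $m'\in w+\mathbb N$ and $f'\ge\bar w$.*

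*Then $A_{\pi(\mathcal F)}(\chi(w,\bar w))$ is regular. It equals $1$ if $w=\bar w$.*

*Proof.* Put $\chi=\chi(w,\bar w)$. We use (1.3), with $\sigma$ the spherical representation formed from the strings of $\mathcal F$.

Call a member $\{e,e'\}$ of $\mathcal F$, with its ends in either order, *dangerous* if $e'\in w+1+\mathbb N$ and $e<\bar w$. By (1.4), only these can produce poles of the $R$-factors.

For a dangerous member, $e<a'-1$ and $e'>a+1\ge a'-1$. It does not cross $(a,a'-1)$, so $e<a$. Since $J$ does not cross $(e,w)$, we have $e+w<0$. Thus $e=-n$, where $n>|w|$ and $n>\frac12$. We put the characters $\chi(e',e)$ into $\sigma$. Then $R(\chi,\sigma^\vee)$ is regular.

Let $I=[-n,b]$ be the dangerous segment with the least $n$. By 5.1, each other dangerous segment has a floor greater than $w$. Its support is either dangerous, or has $f\ge\bar w$, in which case its string contains the string of $\chi$. Joining these segments to their supports, we obtain disjoint chains. All of them satisfy Lemma 1.1, except perhaps the chain $C$ whose lowest segment is $I$.

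*Suppose that $-n$ has a floor $m\ge w$.* We claim $f\ge\bar w$. For $m>w$ this follows from the minimality of $n$. For $m=w$, condition (B) gives $a'\le w+1$, that is, $a\ge\bar w-1$. If $f<\bar w$, then $J$ would cross $(f,m)$. So the claim holds. We join the support to $C$ and apply Lemma 1.1.

*Suppose that there is no such floor.* Since $J$ does not cross $(-n,w)$, the number $n-w$ is odd, and $w+1$ is on the ladder. By (A), again $a'\le w+1$.

If $J$ has length $1$, then $C$ satisfies Lemma 1.1. If $C$ is a single point, then $R(\chi,\sigma_C)$ is regular by (1.4). Otherwise $a\ge1-w$, $w>\frac12$, and $I$ is thick. Since $J$ does not cross $(1-w,w)$, there is a second floor $m'\ge w$. As before, $f'\ge\bar w$.

If the second support is the pair $\{f,m+1\}$, then $w=m+1$, and the union of $C$ with the support satisfies Lemma 1.1. Otherwise detach the point $n+\frac12$ from $C$; it gives a regular operator by (1.4). The rest of $C$, together with the second support, is a chain containing the string of $\chi$.

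So both $R$-factors are regular. By (1.5) the middle factor is regular unless $\bar w\in d+1+\mathbb N$, and it then equals $1$ for $w=\bar w$.

In the excluded case, (C) forces $w=\bar w$. As $J$ crosses no extra barrier, $w$ is an end of a rigid segment $E_0$. There are no dangerous segments now, because all elements are $\ge-d$. We take $\pi_0=\pi(E_0)$ in (1.3), and the middle factor is $1$ by Lemma 5.1.

For $w=\bar w$ the two $R$-factors are mutually inverse, so the product is $1$. ⊠

**5.3. Removal of pairs.** Consider a family in which each barrier is crossed by an even number of members of each length. Initially this is $E$. Suppose some member with center $\tau$ crosses a barrier.

Among the barriers $(u,w)$ crossed at this center, choose one with maximal $y=|w-\tau|$. Take two crossing segments $J_i=[\tau-x_i,\tau+x_i]$, with $x_1\le x_2$. Then $y<x_i<1-y$.

If $x_i>\frac12$, the segment $J_i$ has one barrier, whose right member is at distance $1-x_i>y$ from $\tau$. By (A), only segments with center $\tau$ could cross it. By maximality none does. In particular $x_1+x_2\le1$.

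Remove $J_1$ and $J_2$, and call the remaining family $\mathcal F$. Any barrier $(u',w')$ crossed at the center $\tau$ has $u'\le2\tau-1-w'\le\tau-1+y$. So it is crossed by both $J_i$, and the parity property persists.

Assume $\pi=\pi(\mathcal F)$ is unitary, and put $\chi_x=\chi(\tau+x,\tau-x)$. By Lemma 5.2, applied to both ends, $A_\pi(\chi_x)$ is regular and invertible for $y<x<x_2$.

The invariant form on $(\chi_x\times\chi_{x'})\rtimes\pi$ is given by a product of $A_\pi(\chi_x)$, $A_\pi(\chi_{x'})$ and two operators (1.4). It is therefore nondegenerate on the convex set
$$y<x,\,x'<x_2,\qquad x+x'<1 .$$
On the diagonal this product is $A_\pi(\chi_x)R(\chi_x,\chi_x^{-1})A_\pi(\chi_x)$, which is positive by (1.4). So the form is positive on the whole set. The point $(x_1,x_2)$ lies in its closure. Hence $\mathcal F\cup J_1\cup J_2$ is unitary.

Repeating this, we reach a family in which no barrier is crossed. It still includes all permanent segments and all second supports that are segments.

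**5.4. Removal of single segments.** Suppose the family has nonpermanent members of width $\le2$. Among the shortest of these choose a widest one, $J=[\tau-x,\tau+x]$, and remove it.

The second supports required by Lemma 5.2 are either longer than $J$, or have the same length and smaller width. So they have not yet been removed. Thus $A_\pi(\chi_{x'})$ is invertible for $0\le x'<x$, and it equals $1$ at $x'=0$. If $\pi$ is unitary, this operator is positive, and so $J$ can be put back.

We are left with permanent segments and segments of width $>2$.

**5.5. The remaining family.** Join each remaining segment whose left end has a floor to its support. This divides the parameter into chains. For a chain, let $b$ be the right end of its top segment and $l$ the left end of its lowest segment. Call a chain rigid if its top segment is rigid.

The top segment $U=[e,b]$ of a nonrigid chain has width $>2$. By (C), $b<d+1$.

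**Lemma 5.3.** *Let $b$ refer to a nonrigid chain, and $b',l'$ to another chain with $b'\ge b$. Then $b\le l'+1$.*

*Proof.* Suppose $l'<b-1$. Let $I$ be the lowest segment of the second chain whose right end is $\ge b$. Its left end is $\le l'$. Since $I$ does not cross $(e,b-1)$, this left end is less than $e$.

Thus $U$ lies in $I$. It has width $>2$ and crosses no barrier of $I$ of type (a) or (b). So the left end of $I$ has a floor $m>e$. By (B) and the choice of $I$, we have $b-1\le m<b$. The support has $f\le l'$.

If $f\le e$, then $U$ crosses $(f,m)$. If $f>e$ and $m>b-1$, the support crosses $(e,b-1)$. If $f>e$ and $m=b-1$, condition (1.2) fails. Each case is impossible. ⊠

Call a union of chains a *nest* if it has the following properties, all of which we have now established.

- All elements of its multiset are $\ge-d$.
- All rigid chains, except at most one, are single segments with $l\ge d$.
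- Nonrigid chains have $b<d+1$, have distinct values of $b$, and satisfy Lemma 5.3.
- In a chain with gaps, the lowest segment satisfies $f<m+2$.

**5.6. Nests are unitary.** Shift the nonrigid chains down by small generic amounts, shifting those with smaller $b$ by more. The result is a nest. Since the unitary set is closed, we may assume that the nonrigid chains lie in distinct generic classes.

*First suppose that each chain has at most one gap, and that $f\ge m$ for a gap in a rigid chain.* We begin with the rigid chains that have no gap, which form a unitary parameter by Lemma 5.1. We then add the rigid chain with a gap, if any, and the nonrigid chains in decreasing order of $b$. Let $\pi'$ be the unitary representation constructed so far.

Consider $\chi=\chi(w,\bar w)$, where $w$ and $\bar w$ are less than $d+1$ and less than $l'+1$ for all chains of $\pi'$. If $w$ is congruent modulo $1$ to an end of the lowest segment of such a chain, then the string of that segment, suitably oriented, contains the string of $\chi$. By Lemma 1.1, (1.4) and (1.5), $A_{\pi'}(\chi)$ is regular and invertible, and equals $1$ for $w=\bar w$. Hence
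$$A_{\pi'}(\chi)>0.\tag{5.1}$$

Let $U=[-n,b]$ be the top segment of the next chain. Adding it to $\pi'$ gives a unitary representation $\pi$. This follows from (5.1), or from Lemma 5.1 if $U$ is rigid. If the chain has a gap, it remains to add the support $\{f,m\}$.

Put $\chi=\chi(f,m)$ and $\eta=\chi(b,-n)$. By (1.3), on each $K$-type the spectrum of $A_\pi(\chi)$ is contained in the spectrum of
$$A_{\pi'}(\chi)\cdot R(\chi,\eta)R(\eta,\chi^{-1}).$$
The first factor is positive by (5.1). The product of the other two is self-adjoint, with eigenvalues
$$\prod_{(i,j)\in\lambda}\frac{(b+m+2i-j)(m-n+2i-j)}{(b+f+2i-j)(f-n+2i-j)},\qquad j<\min(f+m,\ b-n).\tag{5.2}$$

The factors involving $b$ are positive. For a chain in a generic class no denominator vanishes. If the first row of $\lambda$ is longer than $(n-m)/2$, the product is zero. Otherwise $m-n+2i-j$ and $f-n+2i-j$ are both negative, because $f<m+2$. So (5.2) is nonnegative.

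A product of two nonnegative operators has nonnegative spectrum. Since $A_\pi(\chi)$ is self-adjoint, $A_\pi(\chi)\ge0$.

For a rigid chain, $f=m$ or $f=m+1$. The first case is (1.1). In the second, replace $(f,m)$ by $(f-\varepsilon,m+\varepsilon)$. Then all the ratios in (5.2) are positive, and we let $\varepsilon\to0$.

*Now take a general nest.* We represent it as a descent of a simpler one. Increase $d$ by $\frac12$, and replace each chain $s_1>\dots>s_h$ by a chain $z_1>\dots>z_{h+1}$, where
$$z_1=s_1+\tfrac12,\qquad z_{h+1}=s_h-\tfrac12,\qquad z_i\in\{s_{i-1}-\tfrac12,\ s_i+\tfrac12\}\quad(1<i\le h).$$
The two options differ only at gaps. Take the second option at the lowest gap of each chain, and the first at the other gaps. The one exception is a rigid chain with a single gap and $m>f$, where we take the first.

The numbers $b$, $l$ and $d$ all increase by $\frac12$, and we obtain a nest again. The gaps of its multiset $E^*$ are gaps of the new chains. Choosing the points $s_i$ in them, and using Lemma 3.1 b) for the cancelled pairs, we see that the original nest is a descent of $E^*$. So it is unitary if the new nest is.

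In a chain with several gaps, this operation shortens the string just above the lowest gap by one, and two gaps merge when that string disappears. In the exceptional case it lowers $m-f$ by one. After finitely many repetitions we reach the case already treated.

Thus every nest is unitary. By 5.3 and 5.4, so is $E$. Theorem 2.1 is proved. ⊠
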